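\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\hess}{{\rm Hess}\,}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Lie}{{\sf L}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rem}[equation]{Remark}
\newenvironment{rmk}{\begin{rem} \em}{\end{rem}}

\begin{document}

\title[Expanding Ricci solitons via surgery]
{Expanding Ricci Solitons with Positive Scalar Curvature via Surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a surgery theorem of Gromov--Lawson type for asymptotically conical
expanding gradient Ricci solitons with positive scalar curvature. It follows
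that strictly stable solitons of this kind exist on the interior of every
compact manifold built from handles of codimension at least three. They realise
all finite connected homotopy types. In dimensions at least five, every simply
connected spin boundary is the link of one of their asymptotic cones, and a
homotopy sphere is such a link exactly when its $\alpha$-invariant vanishes.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{\bf Introduction}

In \cite{BDGW}, Buzano, Dancer, Gallaugher and Wang found asymptotically conical
expanders on products of $\R^2$ with positive Einstein manifolds. They used
these to show that expanders, and their cones, can have exotic smooth
structures, and they gave numerical evidence for examples on some non-trivial
vector bundles. Behind this work lies a general question: which manifolds carry
asymptotically conical expanders, and which links do the cones have? We study
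this question without any symmetry assumption, for solitons with {\em positive
scalar curvature}.

An expanding Ricci soliton, or expander, is a complete metric $g$ together with
a vector field $X$ such that
\begin{equation} \label{soliton}
\ric(g) + \tfrac12\, g = \tfrac12\, \Lie_X g .
\end{equation}
It is of gradient type if $X = \nabla F$ for some function $F$. An expander
asymptotic to a cone $dr^2 + r^2 h$ generates a Ricci flow coming out of that
cone. Such solitons are therefore the models for continuing the flow past a
conical singularity \cite{FIK}, \cite{GS}, \cite{AK}. Blow-up limits of closed
Ricci flows have non-negative scalar curvature, so this sign is the one that
matters for singularities; see \cite{BC}.

The known asymptotically conical examples come mainly from three sources.
Reduction to ordinary differential equations gives solitons on vector bundles
over homogeneous spaces or products of Einstein manifolds \cite{Bry}, \cite{GK},
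\cite{DW}, \cite{BDGW}, \cite{Wi}, \cite{NW}. Some of these have positive scalar
curvature, for instance those found by Nienhaus and Wink on $S^1 \times \R^3$.
Complex geometry gives solitons on resolutions of K\"ahler cones \cite{FIK},
\cite{CD}; see \cite{BCC} for a non-K\"ahler soliton with a K\"ahler cone.
Finally, Schulze--Simon \cite{SS} and Deruelle \cite{De} obtained solitons on
Euclidean space from positively curved cones, and the degree theory of Bamler
and Chen \cite{BC} treats all cones over $S^3/\Gamma$ with non-negative scalar
curvature. Bamler and Chen ask how their degree behaves under boundary connected
sums. As far as we know, there is no operation in the literature which changes
the topology of a given expander.

Our main result (Theorem \ref{mainthm1}) provides such an operation. {\em If a
handle of codimension at least three is attached to a nondegenerate
asymptotically conical expander whose cone has positive scalar curvature, then
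the resulting manifold again carries such an expander.} The new soliton is of
gradient type and has positive scalar curvature. On the link, the construction
performs the surgery of Gromov--Lawson \cite{GL2} and Schoen--Yau \cite{SY}.

By induction, every compact manifold built from handles of codimension at least
three has a strictly stable expander with positive scalar curvature on its
interior (Theorem \ref{mainthm2}). This covers all vector bundles of rank at
least three over arbitrary closed manifolds. It also covers all $W$ of dimension
at least six for which $(W, \partial W)$ is $2$-connected. The codimension cannot
be lowered to two. We then determine which simply connected manifolds of
dimension $n \geq 5$ occur as links, apart from certain spin manifolds with
$n \equiv 1, 2 \pmod 8$, and we settle this question for all homotopy spheres
(Corollary \ref{links}). We also obtain complete examples of infinite topological
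type. The metric on the link is produced by the construction; we do not prescribe it.

The difficulty is that the new handle is very thin. Along its core the soliton
looks like the product of a Euclidean space with a highly curved steady Bryant
soliton. Here the linearised equation has no uniformly bounded inverse in the
usual norms, because a small change in the radius of a thin cylinder moves the
point where it closes up by a long way. We use a weight which accounts for this
amplification. The approximate soliton must then be correspondingly accurate.
We achieve this by choosing the vector field so that the equation holds exactly
in the sphere directions, and by integrating the remaining error along the rays
of the cone.

Several ingredients come from earlier work. Bryant caps in flows coming out of
cylindrical singularities were studied by Angenent, Caputo and Knopf \cite{ACK},
and along submanifolds by Carson \cite{Ca1}, \cite{Ca2}. Scalar curvature was used
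as a barrier for the linearised flow by Anderson--Chow \cite{AC} and
Bamler--Kleiner \cite{BK}. The linear theory on a fixed expander is due to
Deruelle \cite{De}. The nearest gluing theorem known to us is the boundary
connected sum of Poincar\'e--Einstein metrics, due to Mazzeo and Pacard \cite{MP}.

We begin with some general facts about conical expanders, and with uniform
estimates for Bryant's solitons. The construction occupies \S\S 3--5, and its
topological consequences are given in \S 6.

\section{\bf Background on asymptotically conical expanding solitons}

Let $g$ be a metric, with scalar curvature $R$, and $X$ a vector field on a
connected manifold $M$ of dimension $n+1$. We write
\[
E(g,X) = \ric(g) + \tfrac12 g - \tfrac12 \Lie_X g, \qquad
\Delta_X = \Delta + \nabla_X .
\]
Let $\mathring{R}$ be the action of the curvature on symmetric $2$-tensors, with
the sign for which $\mathring{R} g = \ric$, and let $\Lambda$ be its largest
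eigenvalue at each point. With $\Delta_L$ the Lichnerowicz Laplacian, we define
operators on symmetric $2$-tensors and on functions by
\[
\cD k = \Delta_L k + \Lie_X k - k, \qquad \cS = \Delta_X + 2 \Lambda .
\]
The symmetric part of $\nabla X$ is $\ric + \frac12 g - E$, and its skew part
does not contribute to $\langle \cD k, k \rangle$. Hence
$\langle \cD k, k \rangle = \langle \Delta_X k + 2\mathring{R}k - 2E \circ k, k \rangle$.
By Kato's inequality, for every constant $\lambda$,
\begin{equation} \label{kato}
\cS |k| \geq \lambda |k| - |(\cD - \lambda) k| - 2 |E|\,|k|
\quad \mbox{wherever } k \neq 0 .
\end{equation}
On a gradient expander $\cD = \Delta_X + 2 \mathring{R}$.

Let $(N,h)$ be a closed Riemannian $n$-manifold, and put $g_C = dr^2 + r^2 h$ and
$X_C = \frac{r}{2} \partial_r$. We call $(M,g,X)$ {\em conical}, with link $(N,h)$,
if the complement of a compact set is identified with $(r_0, \infty) \times N$ so that
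\begin{equation} \label{AC}
|\nabla^j (g - g_C)| = O(r^{-2-j}), \qquad |\nabla^j (X - X_C)| = O(r^{-1-j})
\qquad (j \geq 0).
\end{equation}
Adding $N$ at $r = \infty$ gives the {\em compactification} of $M$. We say that
$(M,g,X)$ is {\em positive} if the cone has positive scalar curvature, that is,
$R_h > n(n-1)$.

A conical expander is {\em nondegenerate} if $\cD k = 0$ has no non-zero solution
with $|k| = O(r^{-2})$. It is {\em strictly stable} if the same is true of
$\cD k = \lambda k$ for every $\lambda \geq 0$. Eigentensors in $L^2(e^F d\mu_g)$
decay exponentially (see \cite{DOS}, \S 2), so this implies strict stability in
the usual sense.

Since $X$ is unbounded, we need a suitable Schauder estimate. Suppose that $g$
and $X$ are complete, and that $s \leq 1$ and $\varphi$ are positive functions with
\begin{equation} \label{bdd}
\begin{split}
& s^{2+j} \left( |\nabla^j \Rm| + |\nabla^j \Lie_X g| \right) \leq K \qquad (0 \leq j \leq 4), \\
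& s \left( |\nabla \log s| + |\nabla \log \varphi| \right)
  + s^2 \left( |X \log s| + |X \log \varphi| \right) \leq K .
\end{split}
\end{equation}
Put $\|k\|_0 = \sup |k|/\varphi$. Let $\|k\|_{1/2}$ and $\|k\|_{5/2}$ be the suprema
over $x$ of $\varphi(x)^{-1}$ times the $C^{0,1/2}$ and $C^{2,1/2}$ norms of $k$ on
$B(x, \epsilon s(x))$. Here derivatives and difference quotients are measured in the
unit of length $s(x)$, and $\epsilon = \epsilon(n,K)$ is small.

\begin{lemma} \label{schauder}
If $k$ is locally $C^{2,1/2}$, then
$\|k\|_{5/2} \leq C(n,K) \left( \|s^2 \cD k\|_{1/2} + \|k\|_0 \right)$.
The same holds for the operator $\Delta_X - 1$ on functions.
\end{lemma}

\begin{proof}
We use the device of \cite{Cho}, \cite{De}. Fix $x$. For $-\epsilon \leq t \leq 0$,
pull back $g$ and $k$ by the flow of $X$ for time $-s(x)^2 t$, and multiply them by
$s(x)^{-2}$. By (\ref{bdd}), on a ball of definite size the pulled back functions
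$s, \varphi$ remain comparable to $s(x), \varphi(x)$. The metrics are uniformly
bounded in $C^3$, and uniformly positive, after lifting by the exponential map at $x$.

The term $\Lie_X k$ becomes minus the time derivative. So we obtain a uniformly
parabolic system with scalar principal part, whose coefficients and right-hand side
are H\"older continuous in space, uniformly in time. The interior estimates of
\cite{Bra}, \cite{Kn} bound the spatial $C^{2,1/2}$ norm under exactly these
assumptions. We apply them to each component and absorb the lower order coupling
by interpolation.
\end{proof}

The gradient property in the next result was proved in \cite{De} for positive
curvature operator, and in \cite{BC} along deformations of gradient solitons.
Neither result applies to our solitons, so we give a direct argument. The
assertion about scalar curvature is known \cite{Cha}, \cite{BC}.

\begin{prop} \label{gradient}
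A conical expander is of gradient type. If it is positive, then $R > 0$ everywhere.
\end{prop}

\begin{proof}
Extend $r^2$ smoothly to $M$. By (\ref{AC}), $(\Delta_X - 1) r^2$ is bounded together
with its derivatives. Solving Dirichlet problems on an exhaustion and using the
maximum principle, we find $F = r^2/4 + O(1)$ with $\Delta_X F = F$. Lemma
\ref{schauder}, with $s = \varphi = 1$, shows that $Y = X - \nabla F$ is bounded.

Consider the linear equation
\[
\Delta_X V = V + \ric(V) - (\nabla X)^* V, \qquad
\langle (\nabla X)^* V, V' \rangle = \langle V, \nabla_{V'} X \rangle .
\]
The field $\nabla F$ satisfies it, by the Bochner formula. So does $X$, since
$\Delta X = -\ric(X)$ by the Bianchi identity and
$\nabla_X X + (\nabla X)^* X = 2\ric(X) + X$ by (\ref{soliton}). Therefore $Y$ is a
solution, and (\ref{soliton}) gives $\langle \Delta_X Y, Y \rangle = \frac12 |Y|^2$.
Thus $\Delta_X |Y|^2 \geq |Y|^2$. Choose $C>0$ with $F + C > 0$. If $Y \neq 0$, then
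$|Y|^2/(F+C)$ has a positive maximum $m$. At the maximum point
$0 \geq \Delta_X (|Y|^2 - m(F+C)) \geq mC$, which is absurd. Hence $X = \nabla F$.

Now suppose the cone is positive, so that $R>0$ outside a compact set. Let
$\kappa = 2/(n+1)$. The identities $\Delta_X R = -R - 2|\ric|^2$ and
$\Delta F = R + \frac{n+1}{2}$ give
\[
\Delta_X R \leq -(1 + \kappa R) R, \qquad
\Delta_X e^{-\kappa F} \leq -(1 + \kappa R) e^{-\kappa F} .
\]
So $Re^{\kappa F}$ is a supersolution of $\Delta_{(1-2\kappa)X}$ on the precompact
set $\{R<0\}$, which must therefore be empty. The strong maximum principle gives $R>0$.
\end{proof}

\section{\bf Rotationally symmetric solitons}

Fix $q \geq 2$, put $c = 2(q-1)$, and let $g_S$ be the unit metric on $S^q$. For
$\tau \in [0,1]$ let $B_\tau$ be the rotationally symmetric solution of
$\ric + \frac{\tau}{2} g = \hess F$ on $\R^{q+1}$ with sectional curvature $1 - \tau$
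at the origin. Thus $B_0$ is the steady Bryant soliton and $B_1$ is flat. For
$\tau>0$, multiplying the metric by $\tau$ gives a solution of (\ref{soliton}).

We write the metric as $da^2/v + a^2 g_S$, where $v = v(\xi,\tau)$ and $\xi = a^2$.
With $D = \xi \partial_\xi$, the soliton equations become
\begin{gather}
4 v D^2 v - 2 (Dv)^2 + (\tau \xi + c - 4v) Dv + c v (1-v) = 0, \label{ode} \\
\nabla F (\xi) = \tau \xi + c - cv - 2 Dv . \label{drift}
\end{gather}
The radial and tangential sectional curvatures are $-Dv/\xi$ and $(1-v)/\xi$.

We use the following results of Bryant \cite{Bry}; for all dimensions see
\cite{Cho}, Appendix A, and \cite{ACK}, Appendix C. If $\tau<1$, then $B_\tau$ is
complete with positive sectional curvature, and $v$ is defined for all
$\xi \geq 0$. As $\xi \to \infty$, the function $v$ has a positive limit if $\tau>0$,
while $\xi v$ has a positive limit if $\tau = 0$. Near $\xi=0$, $v$ is the convergent
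power series solution $1 - (1-\tau)\xi + \cdots$ of (\ref{ode}), which depends
analytically on $\tau$. So $v$ is smooth on $[0,\infty) \times [0,1]$.

For $\tau > 0$ we define the slope $\theta(\tau) > 0$ and a function $P$ by
\[
\theta(\tau)^2 = \lim_{\xi \to \infty} v(\xi,\tau), \qquad
P = \frac{\theta^2 (\tau \xi + c)}{\tau \xi v} .
\]
Then $\theta(1) = 1$, and $\theta<1$ on $(0,1)$. We need asymptotics which remain
uniform as $\tau \to 0$.

\begin{lemma} \label{uniform}
The function $\log (\theta^2/\tau)$ is smooth on $(0,1]$ and is bounded together
with all its $\tau \partial_\tau$-derivatives. The first of these derivatives tends
to $0$ with $\tau$. Moreover
\[
|D^j (\tau \partial_\tau)^l \log P| \leq C_{jl}/\xi \qquad (\xi \geq 1,\; j, l \geq 0).
\]
In particular $v$ is uniformly comparable to $(\tau \xi + c)/(\xi + c)$.
\end{lemma}

\begin{proof}
Put $w = v/(\tau \xi + c)$, $f = \log (\xi w)$ and $e = c/(\tau \xi + c)$, and define
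$Y$ by $-Dv/v = e + wY$. Note that $De = \tau \partial_\tau e = e^2 - e$. Equation
(\ref{ode}) becomes
\begin{equation} \label{system}
Df = -wY, \qquad 4 w\, DY = -Y + \Pi(e, wY),
\end{equation}
where $\Pi(e,y) = 2(e+y)^2 + 4(e+y) - c - 4(e^2 - e) + 4y(1+y)$.
Let $C_0 \geq 1$ bound $|\Pi|$ on $[0,1] \times [-1,1]$.

For each fixed $\tau \in [0,1]$ the function $f$ is bounded as $\xi \to \infty$. So
there is a point $\xi_0$ at which $w$ and $|wY| = |Df|$ are less than $1/(2C_0)$. The
same $\xi_0$ works for nearby parameters, and by compactness it is enough to treat
these. For $\xi \geq \xi_0$, as long as $|wY| < 1$, the function $w$ decreases and
(\ref{system}) gives $|Y| \leq \max (|Y(\xi_0)|, C_0)$. Hence $|wY| \leq \frac12$
for all $\xi \geq \xi_0$, and $Y$ is bounded. It follows that $w = O(\xi^{-1/2})$.
So $f$ is bounded and $w$ is comparable to $1/\xi$.

Let $\partial = D^j (\tau \partial_\tau)^l$. We show that $\partial f$ and $\partial Y$
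are bounded for $\xi \geq 1$, by induction on $l$ and then on $j$. Differentiating
(\ref{system}) and using the inductive hypothesis gives
\begin{align*}
D \partial f &= O(w) (1 + |\partial f| + |\partial Y|), \\
4 w\, D \partial Y &= - \partial Y + O(w) (|\partial f| + |\partial Y|) + O(1).
\end{align*}
Thus the maximum $m$ of $|\partial f| + |\partial Y|$ on an interval $[\xi_1,\xi_2]$
satisfies $m \leq C(\xi_1) + Cm/\xi_1$. Fixing $\xi_1$ large bounds $m$ independently
of $\xi_2$ and $\tau$.

Consequently $D \partial f = O(1/\xi)$, so $f$ converges at the rate $1/\xi$, with all
derivatives, to $f_\infty = \log(\theta^2/\tau)$. We have $\log P = f_\infty - f$.
Finally, $\tau \partial_\tau f \to 0$ as $\tau \to 0$ for each fixed $\xi$, and by
uniform convergence the same holds for $f_\infty$.
\end{proof}

We next construct the weight function. Put
\[
\varphi_0 = (\tau \xi + c)(\xi + c)^{-3/2} .
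\]

\begin{lemma} \label{barrier}
There is a smooth positive function $G$ on $[0,\infty) \times [0,1]$, independent of
$\xi$ for large $\xi$ and equal to $1$ for $\tau$ near $1$, such that
$(\Delta_{\nabla F} + 2\Lambda)(G \varphi_0) < 0$ on every $B_\tau$.
\end{lemma}

\begin{proof}
We again denote this operator by $\cS$. For $\xi \geq 1$ put
$\sigma = (\tau \xi + c)/\xi$. By Lemma \ref{uniform} and (\ref{drift}), up to errors
$O(\sigma/\xi)$, the quantities $\Delta \varphi_0/\varphi_0$,
$\nabla F(\log \varphi_0)$ and $2\Lambda$ equal $0$, $\tau - \frac32 \sigma$ and
$c/\xi$. Their sum is $-\sigma/2$. Hence $\cS \varphi_0 < 0$ for $\xi \geq K_0$, where
$K_0$ does not depend on $\tau$. On the flat space $B_1$ we have
$\varphi_0 = (\xi+c)^{-1/2}$, and $\cS \varphi_0 < 0$ everywhere because $q+1 \geq 3$.

Let $\tau<1$. Write $k$ for the radial curvature and $L$ for $q-1$ times the
tangential curvature. Off-diagonal tensors have negative $\mathring{R}$-eigenvalues,
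and on diagonal tensors $\mathring{R}$ is the matrix of sectional curvatures. So
$\Lambda$ is the positive root of $\Lambda(\Lambda - L) = qk^2$. On the other hand
$R = q(2k+L)$, and $\Lambda' = |\ric|^2/R$ equals $L + (q+1)k^2/(2k+L)$. Hence
\[
\Lambda' (\Lambda' - L) = q k^2 \, \frac{(q+1) |\ric|^2}{R^2} \geq q k^2 .
\]
Therefore $\Lambda \leq |\ric|^2/R < R$, and the first inequality is strict at
non-Einstein points. (This is a case of the estimate of \cite{AC}, \cite{WC}.) Since
$\Delta_{\nabla F} R = -\tau R - 2|\ric|^2$, we get
\begin{equation} \label{Rbarrier}
\cS (R + \tfrac{\tau}{2}) = -2(|\ric|^2 - \Lambda R) - \tau (R - \Lambda) .
\end{equation}

For $0<\tau<1$, the function $\phi = R + \frac{\tau}{2}$ thus satisfies $\cS \phi<0$.
For $\tau = 0$ we have $\cS R \leq 0$, strictly so outside some ball. Choose a radial
function $f$, constant near infinity, which solves
$\Delta f + \langle \nabla F + 2 \nabla \log R, \nabla f \rangle = -1$ on a larger
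ball. Then $\phi = R(1+tf)$ is positive and satisfies $\cS \phi < 0$ for small $t>0$.
In both cases $\varphi_0/\phi \to 0$ at infinity.

Let $m(x,y)$ be a smooth positive function of $x,y>0$ which is concave,
non-decreasing and homogeneous of degree one, and equals $\min(x,y)$ when
$x/y \notin [\frac12, 2]$. Choose $C$ with $C \varphi_0 > 2 \phi$ on $\{\xi \leq K_0\}$. Then
\[
\cS\, m(\phi, C\varphi_0) \leq m_x\, \cS \phi + C m_y\, \cS \varphi_0 < 0,
\]
and $m(\phi, C\varphi_0)/\varphi_0$ is constant for large $\xi$. This gives a suitable
function $G(\xi)$ for the given $\tau$. The same function works for nearby
parameters, since only a compact range of $\xi$ needs checking. We finish with a
partition of unity in $\tau$.
\end{proof}

\begin{rmk} \label{seed}
For $0 < \tau < 1$, the rescaled $B_\tau$ is a positive conical expander with
compactification $D^{q+1}$. It is strictly stable: apply (\ref{kato}) and
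(\ref{Rbarrier}) at a maximum of $|k|/(R + \frac{\tau}{2})$.
\end{rmk}

\section{\bf Surgery on the link}

From now on $(M,g,X)$ is a positive conical expander with link $(N,h)$ and
compactification $W$. Let $\Sigma \cong S^{p-1}$ be a framed sphere in $N$, where
$1 \leq p \leq n-2$, and put $q = n-p \geq 2$. Let $W'$ be obtained by attaching
$D^p \times D^{q+1}$ to $W$ along $\Sigma$, and let $N' = \partial W'$.

Our construction depends on a large integer $i$, which we usually suppress. Unless
otherwise stated, the constants in $O(\cdot)$ and in the comparability relation
$\approx$ are independent of $i$, and $o(\cdot)$ refers to $i \to \infty$. We fix a
smooth function $\chi: \R \to [0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

Let $\rho$ be the distance from $\Sigma$ and $h_\Sigma$ the induced metric. Using the
framing, made orthonormal, we identify a tubular neighbourhood of $\Sigma$ with a
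subset of $\Sigma \times \R^{q+1}$, and we write $h = d\rho^2 + h_\rho$. Choose
$\tau_0 \in (1 - 1/i, 1)$, and put $\theta_0 = \theta(\tau_0)$ and
$\kappa = 1 - \theta_0^2$. Replace $d\rho^2$ by
\[
\frac{d\rho^2}{1 - \kappa (1 - \chi(2i\rho))} .
\]
If $\tau_0$ is close enough to $1$, the scalar curvature still exceeds $n(n-1)$ for
$\rho \geq 1/2i$. For $\rho \leq 1/2i$ it equals $(1-\kappa) R_h + \kappa R_{h_\rho}$.
This also exceeds $n(n-1)$, because $\rho^2 R_{h_\rho} \to q(q-1)$ as $\rho \to 0$.

After rescaling by $\rho^{-2}$, as $\rho \to 0$, the new metric and the metric
\begin{equation} \label{neck}
h_\Sigma + \frac{d\rho^2}{\theta_0^2 - \rho^2} + \rho^2 g_S
\end{equation}
converge in the same coordinates to the product of $\R^{p-1}$ with a cone of positive
scalar curvature. So we may interpolate between them on $[\rho_1, 2\rho_1]$, for
sufficiently small $\rho_1 \leq i^{-2}$. We also require $\rho_1$ to be small
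compared with $\kappa' = \inf_{\tau \leq \tau_0} (1 - \theta(\tau)^2) > 0$. The result
is a metric $\hat h$ on $N \setminus \Sigma$ with $R_{\hat h} > n(n-1)$. It equals $h$
for $\rho \geq 1/i$, equals (\ref{neck}) for $\rho \leq \rho_1$, and satisfies
\begin{equation} \label{hhat}
\rho^j |\nabla^j (\hat h - h)| = o(1) \qquad (j \geq 0).
\end{equation}

The next lemma closes up the neck. Given a manifold $(Z,h_Z)$ with positive functions
$\psi$ and $\tau$, we let $(\Omega, g_\Omega)$ be the cone over $Z$, and we put
$\theta = \theta(\tau)$, $u = r\psi$ and $\ell_0 = u/\theta$. Define
\[
\omega_j = \ell_0^{j+2} \left( |\nabla^j \Rm(g_\Omega)| + u^{-1} |\nabla^{j+2} u| \right)
 + \ell_0^{j+1} |\nabla^{j+1} \log \tau| .
\]

\begin{lemma} \label{disc}
There are a metric $h_Z$ on an open $p$-disc $Z$ and functions
$\psi: Z \to (0,\rho_1)$ and $\tau : Z \to (0,\tau_0]$ with the following properties.
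\begin{enumerate}
\item[(a)] $\psi^2 + |\nabla \psi|^2 = \theta^2$, that is, $|\nabla u| = \theta$.
\item[(b)] The set $\{\psi > \rho_1/4\}$ is a collar $\Sigma \times (\rho_1/4,\rho_1)$
of the end of $Z$. On it $\tau = \tau_0$ and $h_Z = h_\Sigma + d\psi^2/(\theta_0^2 - \psi^2)$.
\item[(c)] $\omega_j = O(1)$ and $\tau \omega_j = o(1)$ for each $j \geq 0$.
\item[(d)] The scalar curvature of $h_Z + \psi^2 g_S$ exceeds $n(n-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a metric on the closed $p$-disc and a boundary defining function $x$ such that
the metric is $dx^2 + h_\Sigma$ near the boundary. For small $\delta>0$ put
\[
\psi = \delta/x, \qquad \theta = \delta x^{-2} (x^2 + |\nabla x|^2)^{1/2} .
\]
The first piece of $Z$ is $\{\theta \leq 1/i\}$. Here we define $\tau$ by inverting
$\theta(\tau)$, which is possible for small $\theta$ by Lemma \ref{uniform}. This
piece ends in the product collar, at a level $\psi = \psi_1 \approx \sqrt{\delta/i}$.
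Near that level
\begin{equation} \label{hZ}
h_Z = h_\Sigma + \frac{d\psi^2}{\theta(\tau)^2 - \psi^2},
\end{equation}
and $\log \tau$ is an increasing function of $\log \psi$ with bounded derivatives.

Extend $\log \tau$ to a non-decreasing function of $\log \psi$ for
$\psi_1 \leq \psi < \rho_1$, with $\tau = \tau_0$ for $\psi \geq \rho_1/4$. We require
its derivatives to be $O(1)$ on $[\psi_1, 2\psi_1]$ and $O(\mu)$ afterwards, where
$\mu = \kappa'/i$. This is possible for small $\delta$, since
$\log(\rho_1/\psi_1) \to \infty$ as $\delta \to 0$. On this second piece
$\psi/\theta = O(i\rho_1) = o(1)$, and we define $h_Z$ by (\ref{hZ}). Then (a) and
(b) hold.

For (c), note that $\hess u = r(\hess \psi + \psi h_Z)$, and that the length $\ell_0$
on $\Omega$ corresponds to the length $\psi/\theta \leq 1$ on $Z$. On the first piece
$\psi/\theta \approx x$, so $\omega_j = O(1)$. On the second, $\psi/\theta$ times the
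arclength derivative is $(1 - \psi^2/\theta^2)^{1/2} \psi \partial_\psi$, and
\[
\psi \psi'' = \theta^2\, \psi \partial_\psi \log \theta - \psi^2 .
\]
So $\omega_j = O(1)$ there too, and $\omega_j = o(1)$ for $\psi \geq 2\psi_1$. For
$\psi \leq 2 \psi_1$ we have $\tau = O(i^{-2})$. This proves (c).

Finally, $\psi^2$ times the scalar curvature in (d) is
\[
q(q-1)(1 - |\nabla \psi|^2) - 2q \psi \Delta \psi + \psi^2 R_{h_Z} .
\]
For $\psi \leq 2\psi_1$ this is $q(q-1) + O(\theta^2)$. Elsewhere it is at least
$q(q-1)\kappa' - O(\mu + \rho_1^2)$. In both cases it exceeds $n(n-1)\psi^2$.
\end{proof}

By (b), the metrics $\hat h$ and $h_Z + \psi^2 g_S$ fit together when $\psi$ is
identified with $\rho$. They define a metric $h'$ on $N'$ with $R_{h'} > n(n-1)$.

\section{\bf Approximate expanders}

We first build the handle. On $\Omega$ put $A = u^2 - c$. To first approximation,
this is the squared radius at time $1$ of a sphere $S^q$ which starts with radius
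$u$ and moves by Ricci flow. Let
\[
H = \{ (y,z) \in \Omega \times \R^{q+1} : |z|^2 = A(y) \} .
\]
Since $r = (|z|^2 + c)^{1/2}/\psi$ on $H$, we have $H \cong Z \times \R^{q+1}$. On $H$ we put
\begin{equation} \label{weights}
a = |z|, \quad \xi = \frac{A}{\tau}, \quad v = v(\xi,\tau), \quad
s^2 = \frac{A + c\tau}{A + c}, \quad \varphi = (G \varphi_0)(\xi,\tau).
\end{equation}
Let $\partial_A = \nabla u/(2u\theta^2)$, so that $\partial_A A = 1$. Let
$\gamma = g_\Omega - du^2/\theta^2$, which is the metric of the level sets of $u$
extended by zero on $\partial_A$. Define
\begin{equation} \label{gH}
g_H = \gamma + \frac{da^2}{v} + a^2 g_S
    = \gamma + |dz|^2 + \frac{1-v}{4Av}\, dA^2 .
\end{equation}
The second expression shows that $g_H$ is a smooth metric on $H$. Where $A>0$ it is a
warped product with base $g_B = g_\Omega + (P-1)\, du^2/\theta^2$.

We take $X_H = X_C + \beta \partial_A$, lifted so as to be radial in $z$, where
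\begin{equation} \label{beta}
\beta = 4v - \Delta_{g_H} A = -cv - 2A\, \partial_A v - 2Av\, \tr_\gamma (\Lie_{\partial_A} \gamma).
\end{equation}
Then $X_H(A) = A + c + \beta$ is $A$ times a smooth function, so $X_H$ is smooth on $H$.
Put $E_H = E(g_H,X_H)$. For a unit vector $e$ tangent to $S^q$,
\[
E_H(e,e) = \frac{q-1}{A} - \Delta_{g_H} \log a + \frac12 - X_H(\log a)
 = \frac{c - \Delta_{g_H} A + 4v + A - X_H(A)}{2A} = 0 .
\]
The mixed components vanish by symmetry. So, where $A>0$, the tensor $E_H$ is pulled
back from $\Omega$.

On $\{\xi \geq 1\}$ we put $\ell = s \sqrt{\xi}$, and we write $T = O'(f)$ to mean
$|\nabla^j T| = O(f \ell^{-j})$ for all $j$.

\begin{lemma} \label{model}
{\rm (i)} Suppose that $x_i \in H$, that $\xi(x_i)$ converges, and that
$\tau_i = \tau(x_i) \to \tau_*$. Then $g_H/\tau_i$ converges smoothly near $x_i$ to the
product $\R^p \times B_{\tau_*}$. The functions $\xi$, $\tau X_H(\xi)$, $\tau/\tau_i$
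and $\tau X_H (\log \tau)$ converge to $\xi$, $\nabla F(\xi)$, $1$ and $0$. Moreover
$s^{2+j} |\nabla^j E_H|(x_i) \to 0$ for all $j$.

{\rm (ii)} On $\{\xi \geq 1\}$ the tensors $d\log A$, $d\log \tau$ and $\beta \partial_A$
are $O'(\ell^{-1})$, and $E_H = O'(\ell^{-2})$. The curvature of $g_H$ differs by
$O'(\ell^{-2})$ from that of the product of $\R^{p+1}$ with a sphere of radius $a$.
\end{lemma}

\begin{proof}
(i) Near $x_i$ we have $u \approx 1$, $s \approx \tau^{1/2}$ and
$|\partial_A| \approx \ell_0 \approx \tau^{-1/2}$. Thus $s/\ell_0 \approx \tau$. Take
normal coordinates $y'$ on the level set of $A$ through $x_i$, and extend them to be
constant along $\partial_A$. In the variables $y'/\sqrt{\tau_i}$ and $A/\tau_i$, Lemma
\ref{disc}(c) shows that $\gamma/\tau_i$ converges smoothly to the Euclidean metric
and that $\tau/\tau_i \to 1$. Since $A/\tau_i = |z/\sqrt{\tau_i}|^2$, the convergence of
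the metric and of the functions follows from (\ref{gH}), (\ref{beta}) and (\ref{drift}).

The $y'$-component of $X_H$ need not converge, but it does not enter $E_H$. Indeed
$\Lie_{X_C} \gamma = \gamma$ by homogeneity, so
$\gamma - \Lie_{X_H} \gamma = -\beta \Lie_{\partial_A} \gamma$, and this tends to zero
in the rescaled coordinates. The Lie derivative of $da^2/v + a^2 g_S$ involves $X_H$
only through $X_H(z) = (A + c + \beta) z/2A$ and $X_H(\tau) = \beta \partial_A \tau$.
Hence $E_H$ converges smoothly to the tensor $\ric + \frac{\tau_*}{2} g - \hess F$ of
$B_{\tau_*}$, which is zero.

(ii) By Lemma \ref{uniform} we have $\ell \approx A/(u\theta) \leq \ell_0$ and
$v \approx A/\ell^2$. Together with Lemma \ref{disc}(c), it also shows that $d \log A$,
$d \log \tau$ and $d \log v$ are $O'(\ell^{-1})$, and that $du/\theta$ and $P^{\pm 1}$
are $O'(1)$. So the curvature of $g_B$, $\hess a/a$ and $|\nabla a|^2/a^2$ are all
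$O'(\ell^{-2})$. This proves the assertion about curvature. It also shows that $O'$ may
be defined using either $g_\Omega$ or $g_H$. By (\ref{beta}), $\beta = O'(v)$, and so
$\beta \partial_A = O'(\ell^{-1})$. Finally
\[
E_H = \ric(g_B) - q\, \frac{\hess a}{a} - \frac{X_C(P)}{2\theta^2}\, du^2
  - \frac12 \Lie_{\beta \partial_A} g_B ,
\]
and $X_C(P) = (A+c) A^{-1} DP = O'(\ell^{-2})$ by Lemma \ref{uniform}.
\end{proof}

This is not yet accurate enough. We have $s^2 |E_H| = O(\xi^{-1})$, whereas $\varphi$
can be as small as $\xi^{-3/2}$. Let $\Phi_t$ be the flow of $X_C$ on $\Omega$, and on
$\{\xi \geq 1\}$ define
\[
T = -2 \int_0^\infty e^{-t}\, \Phi_t^* E_H \, dt, \qquad \mbox{so that} \qquad
\Lie_{X_C} T - T = 2 E_H .
\]
Along a ray $\tau$ is constant and $dt = dA/(A+c) \approx s^2 d\xi/\xi$. Also
$\ell(\Phi_t x) \geq C^{-1} e^{t/2} \ell(x)$, because $\ell \approx (A/u^2) \ell_0$ and
$A/u^2$ increases. Therefore
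\[
\ell^j |\nabla^j T| (x) \leq C \int_{\xi(x)}^\infty s^2 \ell^j |\nabla^j E_H| \, \frac{d\xi}{\xi} .
\]
By Lemma \ref{model}, $s^2 \ell^j |\nabla^j E_H|$ is $O(1/\xi)$, and it is $o(1)$ for
bounded $\xi$. It follows that
\begin{equation} \label{T}
T = O'(\xi^{-1}), \qquad \ell^j |\nabla^j T| = o(1).
\end{equation}
Put $\zeta = \chi(\xi)(1 - \chi(4\tau))$ and $\tilde g_H = g_H + \zeta T$.

\begin{lemma} \label{error}
On $H$ we have $s^{2+j} |\nabla^j E(\tilde g_H, X_H)| = o(\varphi)$ for all $j$.
\end{lemma}

\begin{proof}
On $\{\xi \geq 1\}$, adding $\zeta T$ to the metric changes the Ricci tensor, and the
Lie derivative along $\beta \partial_A$, by $O'(\xi^{-1} \ell^{-2})$. So
\[
E(\tilde g_H, X_H) = (1 - \zeta) E_H - \tfrac12 X_C(\zeta)\, T + O'(\xi^{-1} \ell^{-2}).
\]
For $\xi \geq 2$ the middle term vanishes. After multiplication by $s^2$, the last term
is $O'(\xi^{-2})$, while $\varphi \geq C^{-1} \xi^{-3/2}$. The first term becomes
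$O'(\xi^{-1})$, but it is present only where $\tau \geq \frac14$, and there
$\varphi \approx \xi^{-1/2}$. Thus the quantity in the lemma is $O(\xi^{-1/2} \varphi)$
for $\xi \geq 2$. On any bounded range of $\xi$ we have $\varphi \approx 1$, and the
quantity is $o(1)$ by Lemma \ref{model}(i) and the second part of (\ref{T}).
\end{proof}

We now attach $H$ to $M$. Near the cone over $\Sigma$, the end of $M$ has coordinates
$(r, \sigma, z)$ with $\sigma \in \Sigma$, $z \in \R^{q+1}$ and $|z| = r\rho$. Put
$\psi = (|z|^2 + c)^{1/2}/r$. Delete $\{\psi \leq \rho_1/4\}$ from $M$, calling the
remainder $M_{\rm out}$, and identify the regions $\{\rho_1/4 < \psi < \rho_1\}$ of
$M_{\rm out}$ and $H$ by means of $(\sigma, \psi, z)$. Call the result $M'$.

The functions $(\sigma, z/r, \sqrt{c}/r)$ are half-space coordinates on $W$. In them
$\psi$ is the distance from $\Sigma$, and $z$ parametrises the open normal hemispheres.
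So we have removed a bundle of half-balls and glued in $D^p$ times a hemisphere. Hence
$M'$ is the interior of $W'$; compare \cite{Ko}, VI.6.

On the end of $M$ put $a = r \tilde\rho$, where $\tilde\rho$ is a fixed function equal
to $\rho$ near $\Sigma$, and smooth and positive elsewhere. Extend $A = a^2$ to a smooth
non-negative function on $M$, and put $b = (A+c)^{1/2}$ and $\tau = \tau_0$. The
formulas (\ref{weights}) then define $s$ and $\varphi$ on all of $M'$. On $M_{\rm out}$
we have $s \to 1$ and $b\varphi \to 1$ uniformly. With $\hat g_C = dr^2 + r^2 \hat h$, set
\[
g_{\rm out} = g + \chi(a) (\hat g_C - g_C) .
\]
The added term is supported in $\{r \geq i\}$. Finally, put $\eta = \chi(4\psi/\rho_1)$,
extended by $1$ to the rest of $M_{\rm out}$, and define
\[
g_i = \eta\, g_{\rm out} + (1 - \eta)\, \tilde g_H, \qquad X_i = \eta X + (1 - \eta) X_H .
\]

\begin{prop} \label{approx}
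For large $i$ the triple $(M', g_i, X_i)$ is conical with link $(N',h')$, and it agrees
with $(M,g,X)$ on any given compact subset of $M$. Moreover:
\begin{enumerate}
\item[(i)] the bounds $($\ref{bdd}$)$ hold with $K$ independent of $i$, and $\varphi = O(1)$;
\item[(ii)] $\| s^2 E(g_i, X_i) \|_{1/2} \to 0$;
\item[(iii)] there are $\epsilon_0 > 0$ and a compact set $M_0 \subset M$, independent
of $i$, such that $s^2 \cS \varphi \leq - \epsilon_0 \varphi$ on $M' \setminus M_0$.
\end{enumerate}
\end{prop}

\begin{proof}
For fixed $i$, the quantities $P - 1$, $T$ and $A/u^2 - 1$ on $H$ are $O(r^{-2})$, and
$\beta \partial_A = O(r^{-1})$, with the corresponding bounds on derivatives. On the
overlap $\psi - \rho = O(r^{-2})$ in the same sense. Interpolating between the
coordinates $\psi$ and $\rho$ therefore gives (\ref{AC}).

We prove (ii) next. Where $\eta = 0$ it follows from Lemma \ref{error}. By (\ref{hhat}),
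the tensor $k_1 = g_{\rm out} - g$ satisfies $|\nabla^j k_1| = o(b^{-j})$. The tensor
$\Lie_{X_C} k_1 - k_1$ is $o(1)$ with all derivatives, and it is supported in
$\{1 \leq a \leq 2\}$. Since $b = O(r)$, it follows from (\ref{AC}) that
$E(g_{\rm out},X)$ and its derivatives are $o(b^{-2})$.

On the overlap $\tilde g_H = g_H$. Put $k_2 = g_H - g_{\rm out}$ and $V = X_H - X$, and
let $X_C$ now denote the field on the end of $M$. We claim that
\begin{equation} \label{overlap}
|\nabla^j k_2| + |\nabla^j \Lie_{X_C} k_2| + |\nabla^{j+1} V| + b^{-1} |V| = o(b^{-1})
\qquad (j \geq 0).
\end{equation}
It suffices to show that the left-hand side is $O(b^{-2})$, and is $o(1)$ for bounded
$a$. Put $\varrho^2 = r^2 - A/\theta_0^2$. By (\ref{neck}) and Lemma \ref{disc}(b),
\begin{align*}
\hat g_C &= d\varrho^2 + r^2 h_\Sigma + \theta_0^{-2} da^2 + a^2 g_S, \\
g_H &= \frac{\varrho^2}{\varrho^2 - c/\theta_0^2}\, d\varrho^2 + r^2 h_\Sigma + v^{-1} da^2 + a^2 g_S, \\
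X_H - X_C &= \frac{\beta}{2 r \theta_0^2}\, \partial_r + \frac{c + \beta}{2A}\, z \cdot \partial_z ,
\end{align*}
where the last formula uses the coordinates $(r,\sigma,z)$. The bound $O(b^{-2})$ follows
from Lemma \ref{uniform} and (\ref{AC}). For bounded $a$ we have $r \to \infty$ and
$v \to 1$, because $\tau_0 \to 1$. Then both $g_H$ and $g_{\rm out}$ approach
$dr^2 + r^2 h_\Sigma + |dz|^2$, together with their derivatives and their Lie derivatives
along $X_C$. Also $(c+\beta)/A \to 0$, by (\ref{beta}). This proves (\ref{overlap}).

Now $|\nabla^j \eta| + |\nabla^j X_C(\eta)| = O(b^{-j})$. So (\ref{overlap}) shows that
$E(g_i,X_i) - E(g_{\rm out},X)$ and its derivatives are $o(b^{-1})$. This proves (ii),
together with its analogue for all higher derivatives.

The bounds in (i) on the curvature, $s$ and $\varphi$ follow from Lemma \ref{model},
(\ref{T}) and the estimates just obtained. Here we use $X_C(\tau) = 0$, and that $X_C(A)$
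equals $A+c$ on $\Omega$ and $A$ on the end of $M$. The bounds on
$\Lie_{X_i} g_i = 2\ric + g_i - 2E$ then follow.

For (iii), consider first the part of $H$ where $\eta = 0$ and $\xi$ is large, so that
$G$ depends only on $\tau$. There $X_C(\log \varphi) = 1 - \frac32 s^{-2}$. By Lemma
\ref{model}(ii) and (\ref{T}),
\[
2\Lambda = c/A + O(\ell^{-2}) = s^{-2} - 1 + O(\ell^{-2}),
\]
and the other terms of $\cS \varphi/\varphi$ are $O(\ell^{-2})$. Hence
$s^2 \cS \varphi/\varphi = -\frac12 + O(1/\xi)$. On the remaining bounded range of $\xi$,
the inequality follows by compactness from Lemmas \ref{model}(i) and \ref{barrier} and
from (\ref{T}). Note that $\R^p \times B_\tau$ has the same $\Lambda$ as $B_\tau$.

On the original soliton, $b\, \cS (b^{-1})$ tends to $-\frac12$ as $A \to \infty$. As
$r \to \infty$ with $A$ bounded, it approaches the corresponding negative quantity on
$B_1$. So it is bounded above by a negative constant outside a compact set $M_0$. On
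$M_{\rm out}$ the function $\cS \varphi/\varphi$ for $(g_i,X_i)$ differs from it by $o(1)$.
This completes the proof.
\end{proof}

\section{\bf Complete expanders with positive scalar curvature}

We now assume that $(M,g,X)$ is nondegenerate, and perturb $(g_i,X_i)$ to an exact
soliton. All norms are those defined by $g_i$, $s$ and $\varphi$.

\begin{prop} \label{linear}
Let $\cD_i$ be the operator of a pair $(g_i', X_i')$ on $M'$. Suppose that
\[
\|g_i' - g_i\|_{5/2} + \sup s |X_i' - X_i| + \sup s^2 |E(g_i',X_i')| \to 0,
\]
and that $X_i' \to X$ in $C^1$ on compact subsets of $M$. Then for large $i$
\[
\|k\|_0 \leq C\, \| s^2 \cD_i k \|_0 ,
\]
with $C$ independent of $i$. Here $k$ is any $C^2$ tensor on $M'$ with
$|k|/\varphi \to 0$ at infinity, or any $C^2$ tensor with zero boundary values on a
compact domain containing the subset $\{r \leq i\}$ of $M$. If $(M,g,X)$ is strictly
stable, the estimate holds for $\cD_i - \lambda$, uniformly in $\lambda \geq 0$.
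\end{prop}

\begin{proof}
Otherwise, along a subsequence, there are $k_i$ and $\lambda_i \geq 0$ with
$\|k_i\|_0 = 1$ and $\|s^2 (\cD_i - \lambda_i) k_i\|_0 \to 0$. If the soliton is only
nondegenerate, we take $\lambda_i = 0$. We may measure $|k_i|$ with $g_i'$. Let $x_i$ be
a point where $|k_i| = \varphi$. There $\cS |k_i| \leq \cS \varphi$, so (\ref{kato}) gives
\[
s^2 \lambda_i - o(1) \leq s^2 \cS \varphi/\varphi \quad \mbox{at } x_i .
\]
Proposition \ref{approx}(iii) remains true for $(g_i',X_i')$, with $\epsilon_0/2$ in place
of $\epsilon_0$. Hence $x_i \in M_0$ for large $i$, and the $\lambda_i$ are bounded. By
interior elliptic estimates a subsequence converges to a tensor $k \neq 0$ on $M$, with
$\cD k = \lambda k$ and $|k| \leq b^{-1}$.

The function $b^{-1}$ does not decay along the cone over $\Sigma$, so we must improve this
bound. For small $t>0$ and large $r_1$, both $r^{-2}$ and $r^t b^{-1}$ are strict
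supersolutions of $\cS$ on $\{r \geq r_1\}$. Choose $C$ with $|k| < Cr^{-2}$ at $r = r_1$.
If $(|k| - Cr^{-2})/(r^t b^{-1})$ were positive somewhere in $\{r>r_1\}$, it would attain a
positive maximum $m$. At that point
\[
\cS \left( |k| - Cr^{-2} - m r^t b^{-1} \right) \leq 0,
\]
contrary to (\ref{kato}). So $|k| = O(r^{-2})$, which contradicts the hypothesis on $(M,g,X)$.
\end{proof}

Apply this first to $(g_i,X_i)$ itself. By the Fredholm alternative, the Dirichlet problem
for $\cD_i$ is uniquely solvable on each large smooth compact domain, with a uniform bound.
We pass to the limit along an exhaustion, using a fixed free ultrafilter so that the limit
depends linearly on the data. With Lemma \ref{schauder}, this gives a right inverse
${\mathcal G}_i$ of $\cD_i$ such that
\[
\| {\mathcal G}_i f \|_{5/2} \leq C\, \| s^2 f \|_{1/2} .
\]

Let $U(k) = \tr_{g_i+k} (\nabla^{g_i+k} - \nabla^{g_i})$ be the DeTurck vector field. Then
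\begin{equation} \label{deturck}
-2 E(g_i + k, X_i + U(k)) = -2E(g_i,X_i) + \cD_i k + Q(k).
\end{equation}
The remainder $Q(k)$ is a sum of terms of the forms $k * \nabla^2 k$,
$\nabla k * \nabla k$ and $\Rm * k * k$, with coefficients depending smoothly on $k$. It
does not involve $X_i$, because $\Lie_{X_i}(g_i + k)$ is affine in $k$. Since
$\varphi = O(1)$, for $k, k'$ in a fixed small ball we have
\[
\| s^2 (Q(k) - Q(k')) \|_{1/2} \leq C \left( \|k\|_{5/2} + \|k'\|_{5/2} \right) \|k - k'\|_{5/2} .
\]
By Proposition \ref{approx}(ii), the map $k \mapsto {\mathcal G}_i (2E(g_i,X_i) - Q(k))$ is
a contraction of a small ball for large $i$. Its fixed point $k_i$ satisfies
$\|k_i\|_{5/2} \to 0$. By elliptic regularity $k_i$ is smooth, and it tends to zero
smoothly on compact subsets of $M$. Thus
\[
g_i' = g_i + k_i, \qquad X_i' = X_i + U(k_i)
\]
is a complete expander on $M'$.

It remains to check (\ref{AC}). Fix $i$, and allow constants to depend on it. At infinity
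$s \approx 1$ and $\varphi \approx 1/r$, so $k_i$ and its first two derivatives are
$O(1/r)$. Let $\Psi_t$ be the dilation $r \mapsto r/\sqrt{t}$. On the annulus
$\{1<r<4\}$ of the cone over $N'$, consider
\[
g(t) = t \Psi_t^* g_i, \qquad k(t) = t \Psi_t^* k_i
\]
for small $t>0$. By (\ref{AC}) for $(g_i,X_i)$, the tensors $t^{-1}(g(t) - g_C)$,
$t^{-1} \Psi_t^* (X_i - X_C)$ and $\Psi_t^* E(g_i,X_i)$ are bounded in $C^\infty$. Since
$\partial_t k(t) = \Psi_t^* (k_i - \Lie_{X_C} k_i)$, the vanishing of (\ref{deturck})
becomes, in local coordinates, a parabolic system
\[
\partial_t k = (g(t) + k)^{jl} \partial_j \partial_l k + \Theta(x,t,k,\partial k).
\]
Here $\Theta$ is smooth in $x$, $k$ and $\partial k$, uniformly in $t$.

We know that $k = O(\sqrt{t})$ and $\partial k = O(1)$. So the leading coefficients are
uniformly continuous, $\Theta$ is bounded, and the initial values are zero. Extend $k$ by
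zero to $t<0$. The parabolic Calder\'on--Zygmund estimates show that $\partial k$ is
H\"older continuous. Repeated use of the spatial Schauder estimates then bounds all spatial
derivatives of $k$ on a smaller annulus, uniformly down to $t=0$. The equation now shows
that they are all $O(t)$. This means that $|\nabla^j k_i| = O(r^{-2-j})$, and so
$(M',g_i',X_i')$ is conical with link $(N',h')$.

By Proposition \ref{gradient}, this soliton is of gradient type and has positive scalar
curvature. Finally, Proposition \ref{linear} applies to $(g_i',X_i')$, and a tensor which
is $O(r^{-2})$ decays faster than $\varphi$. Hence the new soliton is nondegenerate for
large $i$, and it is strictly stable if the old one is. We have proved the following theorem.

\begin{thm} \label{mainthm1}
Let $(M,g,X)$ be a nondegenerate positive conical expander of dimension $n+1 \geq 4$, with
compactification $W$. Let $W'$ be obtained from $W$ by attaching a handle of index $p$, where
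$1 \leq p \leq n-2$. Then $W'$ is the compactification of a sequence of nondegenerate
positive conical expanders. These are of gradient type, have positive scalar curvature, and
converge to $(M,g,X)$ smoothly on compact subsets of $M$. If $(M,g,X)$ is strictly stable,
then so are they. \qed
\end{thm}

A handle of index $p$ in dimension $n+1$ has codimension $n+1-p$. After cancelling
superfluous $0$-handles, we may start from the soliton on the disc given by Remark
\ref{seed}. Induction on the number of handles then yields our existence theorem.

\begin{thm} \label{mainthm2}
Let $W$ be a compact connected manifold of dimension at least four, built from handles of
codimension at least three. Then the interior of $W$ carries a complete, strictly stable,
expanding gradient Ricci soliton with positive scalar curvature, which is asymptotic to a cone
of positive scalar curvature over $\partial W$. \qed
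\end{thm}

\begin{rmk}
Codimension two cannot be allowed. The manifold $T^{n-1} \times D^2$ is built from handles of
codimension at least two, but its boundary $T^n$ has no metric of positive scalar curvature
\cite{GL1}. The link of any conical expander with $R \geq 0$ satisfies $R_h \geq n(n-1)$.
\end{rmk}

\section{\bf Topological examples}

\begin{cor} \label{examples}
Strictly stable, asymptotically conical, gradient expanders with positive scalar curvature exist
\begin{enumerate}
\item[(i)] on every vector bundle of rank at least three over a closed connected manifold;
\item[(ii)] on the interior of every compact connected manifold $W$ of dimension at least six
for which $(W, \partial W)$ is $2$-connected;
\item[(iii)] in the homotopy type of every finite connected complex of dimension $d \geq 2$,
in each dimension at least $2d+1$.
\end{enumerate}
In particular, every finitely presented group is the fundamental group of such a soliton in each
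dimension at least five.
\end{cor}

\begin{proof}
In (i), a handle decomposition of the base gives one of the disc bundle with the same indices.
In (ii), Wall's theorem \cite{Wa} says that $W$ is built from a collar of $\partial W$ using
handles of index at least three, and we turn this decomposition upside down. In (iii), we embed a
simplicial model of the complex in Euclidean space. A smooth regular neighbourhood is built from
handles of index at most $d$.
\end{proof}

We next consider the asymptotic cones. Recall that the $\alpha$-invariant of a closed spin
manifold is the index of its Dirac operator in $KO$-theory.

\begin{cor} \label{links}
Let $N$ be a closed simply connected manifold of dimension $n \geq 5$. Say that $N$ {\em occurs}
if it is the link of a conical gradient expander with positive scalar curvature.
\begin{enumerate}
\item[(i)] If $N$ is a spin boundary, then $N$ occurs.
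\item[(ii)] Suppose that $N$ is not spin, or that $n \not\equiv 1,2 \pmod 8$. Then $N$ occurs if
and only if it is an oriented boundary.
\item[(iii)] A homotopy sphere $N$ occurs if and only if $\alpha(N) = 0$.
\end{enumerate}
\end{cor}

\begin{proof}
The bordism argument is that of \cite{GL2}. If $N = \partial W$ with $W$ spin, interior surgeries
make $W$ $2$-connected. If $N$ is not spin and $W$ is oriented, interior surgeries make $W$ simply
connected with $w_2 : \pi_2(W) \to {\mathbb Z}_2$ an isomorphism. Then $\pi_2(N) \to \pi_2(W)$ is
onto. In both cases $(W,N)$ is $2$-connected, and Corollary \ref{examples}(ii) applies. For
$n \not\equiv 1,2 \pmod 8$, the map from spin bordism to oriented bordism is injective
(\cite{ABP}; see \cite{St}, Chapter XI). This proves (i) and the existence part of (ii).

For the converse we use a theorem of Munteanu and Wang \cite{MW}: a gradient expander of dimension
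$n+1$ with $R \geq -n/2$ is connected at infinity, unless it is the product of a line with a compact
negative Einstein manifold. If $N$ occurred as the link of a non-orientable soliton, the orientation
cover would have two ends and $R>0$. This is impossible, so $N$ is an oriented boundary.

Spin bordism classes are determined by Stiefel--Whitney numbers and $KO$-characteristic numbers
\cite{ABP}. Homotopy spheres are stably parallelisable, so those with $\alpha = 0$ are spin
boundaries. Those with $\alpha \neq 0$ have no metric of positive scalar curvature \cite{Hi}.
This proves (iii).
\end{proof}

Thus every exotic sphere with $\alpha = 0$ in these dimensions gives an expander with positive
scalar curvature whose cone is homeomorphic to $\R^{n+1}$. The case which we leave open is that of
spin manifolds of dimension $1$ or $2$ modulo $8$ which have $\alpha = 0$ and are oriented
boundaries, but not spin boundaries. Their fillings require handles of codimension two.

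Finally, the convergence in Theorem \ref{mainthm1} allows us to attach infinitely many handles.

\begin{cor}
Suppose that $M$ is the union of compact manifolds $D^{n+1} = W_0 \subset W_1 \subset \cdots$, where
$W_{j+1}$ is obtained from $W_j$ by adding a collar and a handle of index between $1$ and $n-2$.
Then $M$ carries a complete gradient expander with positive scalar curvature. In particular, every
countable group is the fundamental group of such a soliton in each dimension at least five.
\end{cor}

\begin{proof}
We construct nondegenerate positive conical expanders $M_j$, together with embeddings of $W_j$ onto
the complement of an end $\{r>r_j\}$ of $M_j$. Given $M_j$, we apply Theorem \ref{mainthm1} with $i$
so large that the handle is attached outside $W_j$. The embedding then extends to $W_{j+1}$, and we
choose $r_{j+1}$ so that $\partial W_j$ and $\partial W_{j+1}$ are at distance at least $2$.

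The change in the metric and the vector field on $W_j$ can be made as small as we wish in $C^j$. So
we can arrange smooth convergence on compact sets to a solution of (\ref{soliton}) on $M$ for which
$R>0$ and all the above distances are at least $1$. The limit is complete. It is of gradient type,
because a smooth limit of exact $1$-forms is exact. For the last assertion we attach a $1$-handle
for each generator and a $2$-handle for each relation, keeping the manifolds orientable.
\end{proof}

\begin{thebibliography}{BDGW}

\bibitem[ABP]{ABP} D. W. Anderson, E. H. Brown and F. P. Peterson, {\em The structure of the Spin
cobordism ring}, Ann. Math., {\bf 86}, (1967), 271--298.
\bibitem[AC]{AC} G. Anderson and B. Chow, {\em A pinching estimate for solutions of the linearized
Ricci flow system on 3-manifolds}, Calc. Var. PDE, {\bf 23}, (2005), 1--12.
\bibitem[ACK]{ACK} S. Angenent, M. C. Caputo and D. Knopf, {\em Minimally invasive surgery for Ricci
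flow singularities}, J. reine angew. Math., {\bf 672}, (2012), 39--87.
\bibitem[AK]{AK} S. Angenent and D. Knopf, {\em Ricci solitons, conical singularities, and
nonuniqueness}, Geom. Funct. Anal., {\bf 32}, (2022), 411--489.
\bibitem[BC]{BC} R. Bamler and E. Chen, {\em Degree theory for 4-dimensional asymptotically conical
gradient expanding solitons}, arXiv:2305.03154.
\bibitem[BCC]{BCC} R. Bamler, E. Chen and R. Conlon, {\em A non-K\"ahler expanding Ricci soliton with
a K\"ahler tangent cone at infinity}, arXiv:2603.25082.
\bibitem[BK]{BK} R. Bamler and B. Kleiner, {\em Uniqueness and stability of Ricci flow through
singularities}, Acta Math., {\bf 228}, (2022), 1--215.
\bibitem[Bra]{Bra} A. Brandt, {\em Interior Schauder estimates for parabolic differential- (or
difference-) equations via the maximum principle}, Israel J. Math., {\bf 7}, (1969), 254--262.
\bibitem[Bry]{Bry} R. Bryant, {\em Ricci flow solitons in dimension three with SO(3)-symmetries},
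preprint, (2005).
\bibitem[BDGW]{BDGW} M. Buzano, A. Dancer, M. Gallaugher and M. Wang, {\em Non-K\"ahler expanding
Ricci solitons II}, arXiv:1311.5097.
\bibitem[Ca1]{Ca1} T. Carson, {\em Ricci flow recovering from pinched discs}, arXiv:1704.06385.
\bibitem[Ca2]{Ca2} T. Carson, {\em Ricci flow from some spaces with asymptotically cylindrical
singularities}, arXiv:1805.09401.
\bibitem[Cha]{Cha} P.-Y. Chan, {\em Curvature estimates and gap theorems for expanding Ricci
solitons}, IMRN, (2023).
\bibitem[Cho]{Cho} O. Chodosh, {\em Expanding Ricci solitons asymptotic to cones}, Calc. Var. PDE,
{\bf 51}, (2014), 1--15.
\bibitem[CD]{CD} R. Conlon and A. Deruelle, {\em Expanding K\"ahler--Ricci solitons coming out of
K\"ahler cones}, J. Diff. Geom., {\bf 115}, (2020), 303--365.
\bibitem[DW]{DW} A. Dancer and M. Wang, {\em Non-K\"ahler expanding Ricci solitons}, IMRN, (2009),
1107--1133.
\bibitem[De]{De} A. Deruelle, {\em Smoothing out positively curved metric cones by Ricci expanders},
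Geom. Funct. Anal., {\bf 26}, (2016), 188--249.
\bibitem[DOS]{DOS} A. Deruelle, T. Ozuch and F. Schulze, {\em Non self-similar solutions to the Ricci
flow coming out of metric cones}, arXiv:2611.16976.
\bibitem[FIK]{FIK} M. Feldman, T. Ilmanen and D. Knopf, {\em Rotationally symmetric shrinking and
expanding gradient K\"ahler--Ricci solitons}, J. Diff. Geom., {\bf 65}, (2003), 169--209.
\bibitem[GK]{GK} A. Gastel and M. Kronz, {\em A family of expanding Ricci solitons}, in Variational
Problems in Riemannian Geometry, Birkh\"auser, (2004), 81--93.
\bibitem[GS]{GS} P. Gianniotis and F. Schulze, {\em Ricci flow from spaces with isolated conical
singularities}, Geom. Topol., {\bf 22}, (2018), 3925--3977.
\bibitem[GL1]{GL1} M. Gromov and H. B. Lawson, {\em Spin and scalar curvature in the presence of a
fundamental group I}, Ann. Math., {\bf 111}, (1980), 209--230.
\bibitem[GL2]{GL2} M. Gromov and H. B. Lawson, {\em The classification of simply connected manifolds
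of positive scalar curvature}, Ann. Math., {\bf 111}, (1980), 423--434.
\bibitem[Hi]{Hi} N. Hitchin, {\em Harmonic spinors}, Adv. Math., {\bf 14}, (1974), 1--55.
\bibitem[Kn]{Kn} B. Knerr, {\em Parabolic interior Schauder estimates by the maximum principle},
Arch. Rational Mech. Anal., {\bf 75}, (1980), 51--58.
\bibitem[Ko]{Ko} A. Kosinski, {\em Differential Manifolds}, Academic Press, (1993).
\bibitem[MP]{MP} R. Mazzeo and F. Pacard, {\em Maskit combinations of Poincar\'e--Einstein metrics},
Adv. Math., {\bf 204}, (2006), 379--412.
\bibitem[MW]{MW} O. Munteanu and J. Wang, {\em Analysis of weighted Laplacian and applications to
Ricci solitons}, Comm. Anal. Geom., {\bf 20}, (2012), 55--94.
\bibitem[NW]{NW} J. Nienhaus and M. Wink, {\em New expanding Ricci solitons starting in dimension
four}, arXiv:2307.16683.
\bibitem[SY]{SY} R. Schoen and S. T. Yau, {\em On the structure of manifolds with positive scalar
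curvature}, Manuscripta Math., {\bf 28}, (1979), 159--183.
\bibitem[SS]{SS} F. Schulze and M. Simon, {\em Expanding solitons with non-negative curvature
operator coming out of cones}, Math. Z., {\bf 275}, (2013), 625--639.
\bibitem[St]{St} R. Stong, {\em Notes on Cobordism Theory}, Princeton University Press, (1968).
\bibitem[Wa]{Wa} C. T. C. Wall, {\em Geometrical connectivity I}, J. London Math. Soc. (2), {\bf 3},
(1971), 597--604.
\bibitem[Wi]{Wi} M. Wink, {\em Cohomogeneity one Ricci solitons from Hopf fibrations}, Comm. Anal.
Geom., {\bf 31}, (2023).
\bibitem[WC]{WC} J.-Y. Wu and J.-B. Chen, {\em Pinching estimates for solutions of the linearized
Ricci flow system in higher dimensions}, Diff. Geom. Appl., {\bf 46}, (2016).

\end{thebibliography}
\end{document}
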